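\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\W}{\mathcal W}
\newcommand{\RP}{\mathbb{RP}^3}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Explicit gap theorem and Minkowski inequality]{An Explicit Gap Theorem for the Willmore Energy and a sharp Minkowski Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We strengthen the Willmore inequality $\W\ge 2\pi^2$ of Marques and Neves in every genus: the excess $\W-2\pi^2$ is at least one ninth of the infimum of $\int H^2$ over all M\"obius images of the surface in $S^3$. For antipodally symmetric surfaces of odd genus we prove the sharp inequality $\mathrm{Area}^2+(\int |H|)^2\ge 4\pi^4$, with equality exactly for the product tori. In that class the Willmore inequality therefore already holds with the $L^1$ norm of the mean curvature.
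\end{abstract}
\maketitle

\section{Introduction}

The Willmore energy of a closed connected surface $\Sigma$ immersed in the unit sphere $S^3$ is
\[
\W(\Sigma)=\int_\Sigma(1+H^2)\,d\mu ,
\]
where $H$ is the average of the principal curvatures. The sum is M\"obius invariant, but its two terms are not. We measure the failure of $\Sigma$ to be conformally minimal by
\[
\delta(\Sigma)=\inf_{\Phi}\int_{\Phi(\Sigma)}H^2\,d\mu=\W(\Sigma)-\sup_\Phi|\Phi(\Sigma)|,
\]
where $\Phi$ runs over the M\"obius group and $|\cdot|$ denotes area. The last supremum is the conformal area of Li and Yau \cite{LY}.

Willmore \cite{Will} conjectured that $\W\ge2\pi^2$ for tori. Ros \cite{Ros} proved this for antipodally symmetric surfaces of odd genus (see also Topping \cite{Top}), and Marques and Neves \cite{MN} proved it for all surfaces of positive genus. Ni and Wang \cite{NW} recently treated tori in every codimension, and L.~Heller and S.~Heller \cite{HH} identified the minimizers of large genus in $S^3$.

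It is natural to ask how far above $2\pi^2$ a given surface must lie. Mondino and Nguyen \cite{MoN} showed that a gap separates the Clifford torus from the other Willmore tori and from the surfaces of higher genus. Bi and Zhou \cite{BZ} proved that a surface of positive genus with energy close to $2\pi^2$ is quantitatively close to a conformal Clifford torus. These results give no value for their constants. Our first result is explicit and needs no smallness assumption.

\begin{theorem}[Explicit Gap Theorem]\label{thm:gap}
Every closed connected immersed surface $\Sigma$ in $S^3$ which is not a topological sphere satisfies
\begin{equation}\label{eq:gap}
\W(\Sigma)\ge 2\pi^2+\tfrac19\,\delta(\Sigma).
\end{equation}
Equality holds only for the M\"obius images of the Clifford torus.
\end{theorem}

\begin{remark}
Equivalently, $\sup_\Phi\int_{\Phi(\Sigma)}(1+\frac89H^2)\,d\mu\ge2\pi^2$. In particular, conformal area at most $2\pi^2-\varepsilon$ forces $\W\ge2\pi^2+\varepsilon/8$. With an unspecified constant in place of $\frac19$, inequality \eqref{eq:gap} follows from \cite{BZ}.
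\end{remark}

The product torus $T_r=S^1(\cos r)\times S^1(\sin r)$ has area $2\pi^2\sin2r$ and $\int|H|=2\pi^2|\cos2r|$. For $r$ near $\pi/4$ its area is maximal among its M\"obius images \cite{MR}, so the constant in \eqref{eq:gap} cannot exceed $\frac12$. In the class considered by Ros we reach $\frac12$, through an inequality which is linear in the mean curvature.

\begin{theorem}[Minkowski Inequality]\label{thm:mink}
Let $\Sigma=-\Sigma\subset S^3$ be a closed connected embedded surface of odd genus. Orient it by a normal pointing into a side of volume at least $\pi^2$, with $H>0$ where motion along this normal increases area. Then, with $H_+=\max(H,0)$,
\begin{equation}\label{eq:mink}
|\Sigma|^2+\Big(\int_\Sigma H_+\,d\mu\Big)^2\ge4\pi^4 .
\end{equation}
Equality holds if and only if $\Sigma$ is congruent to a product torus.
\end{theorem}

No convexity is assumed. In $\mathbb R^3$, inequalities of Minkowski type without convexity are studied in \cite{DHMT}.

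\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{thm:mink},
\[
\int_\Sigma\sqrt{1+H^2}\,d\mu\ge2\pi^2,\qquad
|\Sigma|\,\W(\Sigma)\ge4\pi^4,\qquad
\W(\Sigma)\ge2\pi^2+\frac12\int_\Sigma H^2\,d\mu .
\]
The first two inequalities are equalities for all product tori, and the constant $\frac12$ is optimal.
\end{corollary}

Finally, the higher genus gap of \cite{MoN} has no counterpart for \eqref{eq:mink}.

\begin{theorem}\label{thm:genus}
In every odd genus $g\ge3$, the infimum of the left side of \eqref{eq:mink} is $4\pi^4$, and it is not attained.
\end{theorem}

These results fall short of determining the gaps of \cite{MoN}. For conformally minimal surfaces Theorem \ref{thm:gap} says no more than \cite{MN}, and we do not know its optimal constant.

The proofs in \cite{Ros,MN} bound the area of a parallel surface by $\W$, discarding the trace-free curvature. Gauss--Bonnet should recover part of what is discarded, but parallel surfaces have creases and uncontrolled topology. We therefore apply Gauss--Bonnet to surfaces of least area which separate $\Sigma$ from a parallel set. Differential inequalities for a least area function go back to Bavard--Pansu \cite{BP} and Bray \cite{Bray}. Related uses of separating minimizers appear in Huisken--Ilmanen \cite{HI} and Gromov \cite{Gr}.

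Section \ref{sec:prel} fixes the notation and states the results we quote. In Section \ref{sec:gap} we study the separating surfaces, improve the area estimate of Ros, and prove Theorem \ref{thm:gap}. Section \ref{sec:mink} contains the proofs of Theorem \ref{thm:mink} and Corollary \ref{cor}, and Section \ref{sec:genus} that of Theorem \ref{thm:genus}.

\section{Preliminaries}\label{sec:prel}

Let $N$ be $S^3$ or $\RP=S^3/\pm1$. We write $|E|$ and $P(E)$ for the volume and perimeter of $E\subset N$. Let $\Sigma\subset N$ be a smooth closed connected surface which divides $N$ into a compact region $\Omega$ and an open region $D$. Let $\nu$ be the unit normal into $D$, and put $d=\dist(\cdot,\Omega)$. The principal curvatures are signed so that $F_s(x)=\exp_x(s\nu(x))$ has Jacobian
\[
J_s=(\cos s+k_1\sin s)(\cos s+k_2\sin s).
\]
Set $A=|\Sigma|$, $M=\int_\Sigma H_+$ and $W_+=\int_\Sigma(1+H_+^2)$. For $0\le t\le\pi/2$ define
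\begin{equation}\label{eq:phi}
\phi_t(H)=\max_{0\le s\le t}(\cos s+H\sin s)_+^2=1+H_+^2-(H\cos t-\sin t)_+^2
\end{equation}
and $R(t)=\int_\Sigma\phi_t(H)$.

Each point of $\{d=t\}$ is of the form $F_t(x)$ with both factors of $J_t(x)$ nonnegative. The area formula then gives the estimate of Ros \cite{Ros},
\begin{equation}\label{eq:ros}
P(\{d\ge t\})\le R(t)\le W_+\qquad(0<t<\pi/2).
\end{equation}
If $N=S^3$ and $t\ge\pi/2$, then $\{d\ge t\}$ is an intersection of convex balls, so its perimeter is at most $4\pi$.

The next statement is the lower bound for the width of the canonical family, established in the proof of \cite[Theorem A]{MN}. The members of that family are the parallel surfaces below and round spheres.

\begin{theorem}[Marques--Neves]\label{thm:MN}
Let $\Sigma\subset S^3$ be embedded and of positive genus. The supremum of $P(\{d\ge t\})$, over all M\"obius images of $\Sigma$, both choices of side and all $t>0$, is at least $2\pi^2$.
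\end{theorem}

By Ritor\'e and Ros \cite{RR}, the isoperimetric regions of $\RP$ are geodesic balls, tubes about projective lines, and their complements. A tube of radius $r$ has volume $\pi^2\sin^2r$ and perimeter $\pi^2\sin 2r$. A ball of radius $r$ has volume $\pi(2r-\sin2r)$ and perimeter $4\pi\sin^2r$. The ball of volume $\pi^2/2$ has perimeter $\sigma=10.5\ldots>\pi^2$. Comparing these values, we obtain
\begin{equation}\label{eq:cheeger}
P(E)\ge2|E|\qquad\text{for }E\subset\RP,\quad |E|\le\pi^2/2 .
\end{equation}
If $|E|=\pi^2/2$, equality holds only for a tube of radius $\pi/4$, up to a null set.

We also need an elementary comparison lemma.

\begin{lemma}\label{lem:ode}
Let $u$ be continuous on an open interval of length at most $\pi/2$. Suppose that for each $s$ there is a number $m(s)$ with
\[
u(s+h)\le u(s)\cos2h+m(s)\sin2h+o(h^2)\qquad\text{as }h\to0 .
\]
Let $s_0<s_1$, and let $w$ solve $w''+4w=0$ and agree with $u$ at $s_0$ and $s_1$. Then $u\ge w$ on $[s_0,s_1]$, and
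\[
u(s_1)\le u(s_0)\cos2(s_1-s_0)+m(s_0)\sin2(s_1-s_0).
\]
\end{lemma}

\begin{proof}
Choose $\lambda>2$ such that $\psi(s)=\cos\lambda(s-\frac{s_0+s_1}2)$ is positive on $[s_0,s_1]$. Suppose that $(u-w)/\psi$ has a negative minimum $-\varepsilon$. Then $v=w-\varepsilon\psi$ touches $u$ from below at an interior point, where the hypothesis gives $v''+4v\le0$. But $v''+4v=\varepsilon(\lambda^2-4)\psi>0$. Hence $u\ge w$. It follows that $w'(s_0)\le2m(s_0)$, which is the second assertion.
\end{proof}

\section{Gap Theorem for Surfaces of Positive Genus}\label{sec:gap}

Before proving Theorem \ref{thm:gap}, we construct the separating surfaces, in either of the spaces $N$. Fix $0<t<\pi/2$ and a nonempty compact set $Z\subset\{d\ge t\}$. For $0<s<t$, the open sets
\[
O_s=\{d<s\},\qquad K_s=\{\dist(\cdot,Z)<t-s\}
\]
are disjoint. Define
\[
a(s)=\min\{P(E):K_s\subset E\subset N\setminus O_s\}.
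\]
The set $\{d\ge s\}$ is a competitor. So the minimum exists by BV compactness, and $a(s)\le R(s)$ by \eqref{eq:ros}. We denote by $H_E$ the mean curvature of $\partial E$ for the normal $\nu_E$ pointing into $E$, with the sign convention of Section \ref{sec:prel}.

\begin{lemma}\label{lem:min}
The function $a$ is continuous on $(0,t)$. Every minimizer $E$ for $a(s)$ has a closed representative with the following properties.
\begin{enumerate}
\item[(i)] $\partial E$ is a closed embedded $C^1$ surface, of class $W^{2,q}$ for all $q<\infty$.
\item[(ii)] $H_E\ge-\cot(t-s)$ a.e., and $H_E\le0$ a.e.\ outside $\{d=s\}$.
\item[(iii)] Let $p=\cos s+H\sin s$ and $p'=H\cos s-\sin s$ on $\Sigma$. If $f$ is nondecreasing and vanishes on $(-\infty,0]$, then
\[
\int_{\partial E}f(H_E)\le\int_{\Sigma\cap\{p'>0\}}f(p'/p)\,p^2 .
\]
\item[(iv)] With $m=\int_{\partial E}H_E$, as $h\to0$ from either side,
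\[
a(s+h)\le a(s)\cos2h+m\sin2h+2\pi\chi(\partial E)\sin^2h+o(h^2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $B$ be a ball of radius $\rho<\pi/2$. Extend its outer normal to a smooth vector field of length at most one, and let $\Lambda_\rho$ bound its divergence. For every set $F$ of finite perimeter, the divergence theorem gives $P(B)\le P(F\cap B)+\Lambda_\rho|B\setminus F|$. Since $P(F\cup B)+P(F\cap B)\le P(F)+P(B)$, we get
\[
P(F\cup B)\le P(F)+\Lambda_\rho|B\setminus F| .
\]
By iteration and lower semicontinuity, this holds with $B$ replaced by any union of open balls of radius $\rho$. Apply it to $F$ and $K_s$, and then to the complement of $F\cup K_s$ and $O_s$. With $\Lambda=\max(\Lambda_s,\Lambda_{t-s})$ this yields
\[
P(E)\le P\big((F\cup K_s)\setminus O_s\big)\le P(F)+\Lambda|E\triangle F| .
\]
In dimension three, such almost minimizers have $C^{1,\alpha}$ boundary \cite{Tam,Mag}. The distributional mean curvature is bounded, so elliptic regularity gives $W^{2,q}$.

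In particular $\nu_E$ is differentiable almost everywhere. The area formula holds for the $W^{1,q}$ maps $y\mapsto\exp_y(h\nu_E(y))$, $q>2$, by \cite{MM}. The Gauss--Bonnet formula and Willmore's inequality $\W\ge4\pi$ in $S^3$ extend to each component of $\partial E$ by smooth approximation.

(ii) Outside $\{d=s\}$ we may enlarge $E$, so $H_E\le0$ there. Outside $\overline{K_s}$ we may shrink $E$, so $H_E\ge0$ there. At a point of $\partial E\cap\overline{K_s}$, a ball of radius $t-s$ touches $\partial E$ from inside, which gives $H_E\ge-\cot(t-s)$.

(iii) By (ii), only $C=\partial E\cap\{d=s\}$ contributes. Each $y\in C$ equals $F_s(x)$ for a nearest point $x\in\Sigma$. The ball of radius $s$ about $x$ touches $E$ from outside at $y$, so $\nu_E(y)=\partial_sF_s(x)$.

The image of $\{J_s=0\}$ has zero area. We may therefore assume that both factors of $J_s(x)$ are positive. Near such an $x$, the map $F_s$ is an immersion with mean curvature $\partial_sJ_s/2J_s$. Two $W^{2,q}$ graphs have the same second derivatives almost everywhere on the set where they agree. Hence $H_E=\partial_sJ_s/2J_s$ almost everywhere on $C$.

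Write $J_s=p^2(1-\kappa^2\sin^2s/p^2)$, where $\kappa=(k_1-k_2)/2$. Since $\sin s/p$ increases with $s$, we have $J_s\le p^2$ and $\partial_sJ_s/2J_s\le p'/p$. The area formula gives (iii).

(iv) For small $h>0$ put $E_h=\{\dist(\cdot,N\setminus E)\ge h\}$, and for small $h<0$ put $E_h=\{\dist(\cdot,E)\le|h|\}$. In both cases $E_h$ is a competitor for $a(s+h)$. Its boundary lies in the image of $y\mapsto\exp_y(h\nu_E(y))$. Thus $a(s+h)\le\int_{\partial E}|J^E_h|$, where $J^E_h$ is the Jacobian of this map.

Let $k$ be the largest absolute value of a principal curvature of $\partial E$. Where $J_h^E<0$, we have $k\ge\cot|h|$ and $|J^E_h|\le4k^2\sin^2h$. Since $k\in L^2$, replacing $|J_h^E|$ by $J_h^E$ changes the integral by $o(h^2)$. By Gauss--Bonnet, the product of the principal curvatures has integral $2\pi\chi(\partial E)-a(s)$. Expanding $J_h^E$ proves (iv).

Finally, (iv) shows that $a$ is upper semicontinuous, and BV compactness shows that it is lower semicontinuous.
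\end{proof}

\begin{lemma}\label{lem:int}
Put $a_0=\liminf_{s\downarrow0}a(s)$, so that $0\le a_0\le A$. Suppose that the minimizers for all $s\in(0,s_1)$ satisfy $\chi(\partial E)\le\chi_0$. Then
\[
a(s)\le a_0\cos2s+M\sin2s+2\pi\chi_0\sin^2s\qquad\text{for }0<s<s_1 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:min}(iv), the function $u=a-\pi\chi_0$ satisfies the hypothesis of Lemma \ref{lem:ode}. Lemma \ref{lem:min}(iii) with $f(x)=x_+$ gives $\limsup_{s\downarrow0}m(s)\le M$. Let $s_0\downarrow0$ in Lemma \ref{lem:ode}, along a sequence with $a(s_0)\to a_0$.
\end{proof}

We can now improve \eqref{eq:ros}. If the separating surface is connected, Gauss--Bonnet gives a gain. If it is disconnected, its Willmore energy is at least $8\pi$, and this gives a different gain.

\begin{proposition}\label{prop:ros}
Let $N=S^3$ and $4\pi\le W_+\le8\pi$. Put
\[
\ell=\frac{(W_+-4\pi)(8\pi-W_+)}{4\pi}.
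\]
Then, for $0<t<\pi/2$ and $\tau=\min(t,\pi/4)$,
\[
P(\{d\ge t\})\le R(t)-\ell\sin^2\tau .
\]
\end{proposition}

\begin{proof}
Write $\alpha=W_+-4\pi$, $\beta=8\pi-W_+$ and $Z=\{d\ge t\}$. If $Z$ is empty, the claim holds because $R(t)\ge W_+\sin^2t$ and $\ell\le W_+$. Otherwise, let $E$ be a minimizer for $a(s)$, and put $r=t-s$.

Take $z\in\partial Z$ and a shortest segment from $\Omega$ to $z$. Its point $y$ at distance $s$ from $\Omega$ lies in $\overline{O_s}\cap\overline{K_s}\subset\partial E$. The ball of radius $r$ about $z$ lies in $E$ and touches $\partial E$ at $y$. Hence $z=\exp_y(r\nu_E(y))$, and both factors of $J_r^E(y)$ are nonnegative wherever they are defined. The area formula gives
\[
P(Z)\le\int_{\partial E}(\cos r+H_E\sin r)_+^2 .
\]
Where $H_E\ge0$, the integrand is at most $\phi_r(H_E)$. Where $-\cot r\le H_E<0$, it is at most $1-(1+H_E^2)\sin^2r$. These cases cover almost all of $\partial E$, by Lemma \ref{lem:min}(ii).

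Where $p'>0$, the addition formulas give $p^2(\phi_r(p'/p)-1)=\phi_t(H)-\phi_s(H)$. Lemma \ref{lem:min}(iii) with $f=\phi_r-1$ therefore yields
\begin{equation}\label{eq:two}
R(t)-P(Z)\ge R(s)-a(s)+\sin^2r\int_{\{H_E<0\}}(1+H_E^2).
\end{equation}
With $f(x)=x_+^2$, the same lemma and \eqref{eq:phi} give
\[
\int_{\{H_E\ge0\}}(1+H_E^2)\le R(s)+\int_\Sigma(p')_+^2=W_+ .
\]
If $\partial E$ is disconnected, its Willmore energy is at least $8\pi$. In that case the last integral in \eqref{eq:two} is at least $\beta$.

Let $s_1$ be the infimum of those $s$ for which some minimizer has disconnected boundary, with $s_1=t$ if there are none. For $s<\min(s_1,\tau)$, Lemma \ref{lem:int} with $\chi_0=2$ gives
\[
a(s)\le A\cos2s+M\sin2s+4\pi\sin^2s .
\]
On the other hand,
\[
R(s)\ge\int_\Sigma(\cos s+H_+\sin s)^2=A\cos2s+M\sin2s+W_+\sin^2s .
\]
Thus $R(s)-a(s)\ge\alpha\sin^2s$.

If $s_1\ge\tau$, let $s\uparrow\tau$ in \eqref{eq:two}. We obtain $R(t)-P(Z)\ge\alpha\sin^2\tau\ge\ell\sin^2\tau$.

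If $s_1<\tau$, let $s\to s_1$ along values with a disconnected minimizer. We use the continuity of $a$ if $s_1>0$, and $a\le R$ if $s_1=0$. This gives
\[
R(t)-P(Z)\ge\alpha\sin^2s_1+\beta\sin^2(\tau-s_1)\ge\frac{\alpha\beta}{\alpha+\beta}\sin^2\tau .
\]
The last step follows from $\sin\tau\le\sin s_1+\sin(\tau-s_1)$ and Cauchy--Schwarz. Since $\alpha+\beta=4\pi$, the proof is complete.
\end{proof}

\medskip
\noindent\textbf{Proof of Theorem \ref{thm:gap}.}
Write $\W=\W(\Sigma)$ and $\delta=\delta(\Sigma)$. The conformal area is at least $4\pi$ \cite{LY}, so $\delta\le\W-4\pi$. If $\W\ge20.7$, then $8\W>18\pi^2-4\pi$, and \eqref{eq:gap} holds strictly.

Assume now that $\W<20.7$. Since $\W<8\pi$, the surface is embedded \cite{LY}, so it is orientable and of positive genus. Fix $0<\eta<0.03$. By Theorem \ref{thm:MN}, after a M\"obius transformation and a choice of side, there is $t>0$ with
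\[
P(\{d\ge t\})>2\pi^2-\eta>19.7 .
\]
Then $t<\pi/2$, and \eqref{eq:ros} gives $19.7<W_+<20.7$. In this range $\ell>2.86$. Proposition \ref{prop:ros} forces $t<\pi/4$, because $20.7-\ell/2<19.7$.

Put $X^2=\int_\Sigma(H\cos t-\sin t)_+^2$ and $Y^2=\int_\Sigma H_+^2$. By Proposition \ref{prop:ros} and \eqref{eq:phi},
\[
X^2+\ell\sin^2t\le W_+-2\pi^2+\eta .
\]
The triangle inequality in $L^2$ gives $Y\cos t\le X+\sqrt A\sin t$. Hence
\[
Y^2\le(X+\sqrt A\sin t)^2+Y^2\sin^2t
\le\Big(1+\frac{A+Y^2}{\ell}\Big)(X^2+\ell\sin^2t).
\]
Since $A+Y^2=W_+$ and $1+W_+/\ell<8.3$, we conclude that
\[
2\pi^2-\eta\le A+\Big(1-\frac1{8.3}\Big)Y^2\le\W-\frac{\W-A}{8.3}\le\W-\frac{\delta}{8.3}.
\]
Letting $\eta\to0$ proves \eqref{eq:gap}. Equality there forces $\delta=0$ and $\W=2\pi^2$, so $\Sigma$ is a conformal Clifford torus by \cite{MN}.
\hfill$\Box$

\section{Minkowski Inequality for Antipodal Surfaces}\label{sec:mink}

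Let $\Sigma$ be as in Theorem \ref{thm:mink}. The antipodal map preserves its two sides. Otherwise the quotient would be a one-sided surface in $\RP$, which has odd Euler characteristic, and $\Sigma$ would have even genus.

We pass to $N=\RP$ and keep the notation $\Sigma,\Omega,D,A,M$ for the quotient. Thus $|D|\ge\pi^2/2$, and $\Sigma$ contains a loop which is not contractible in $\RP$. We must show that
\[
b:=\sqrt{A^2+M^2}\ge\pi^2 .
\]

\begin{lemma}\label{lem:comp}
Suppose that $b\le\pi^2$ and $0<t<\pi/2$. Let $Z\subset\{d\ge t\}$ be compact and connected, with $|Z|\ge\pi^2/2$. Assume that $Z$ has full measure in the component of $\{d\ge t\}$ which contains it. Then all minimizers satisfy $\chi(\partial E)\le0$, and
\begin{equation}\label{eq:comp}
P(Z)\le\liminf_{s\uparrow t}a(s)\le a_0\cos2t+M\sin2t\le b .
\end{equation}
\end{lemma}

\begin{proof}
The sets $K_s$ and $O_s$ are connected. So a minimizer $E$ and its complement are both connected, since we could otherwise remove or fill a component. Every two-sided closed surface in $\RP$ separates, so $\partial E$ is connected. It is also orientable.

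Suppose that $\partial E$ is a sphere. By van Kampen's theorem, $\mathbb Z_2$ is the free product of the fundamental groups of its two sides. The side containing $\Sigma$ is not simply connected, so $E$ is. Hence $E$ lifts to a subset of $S^3$ with volume in $[\pi^2/2,\pi^2]$. The isoperimetric inequality in $S^3$ gives $a(s)\ge\sigma>\pi^2$.

It follows that $\chi(\partial E)\le0$ whenever $a(s)<\sigma$. The latter holds for small $s$, because $a(s)\le R(s)\to A$. On the maximal interval $(0,s_1)$ where it holds, Lemma \ref{lem:int} gives
\[
a(s)\le a_0\cos2s+M\sin2s\le b<\sigma .
\]
By continuity, $s_1=t$.

Each minimizer contains $Z$ and lies in the component of $\{d\ge s\}$ containing $Z$. As $s\uparrow t$, these components decrease to the component of $\{d\ge t\}$ containing $Z$. So the minimizers converge to $Z$ in measure, and lower semicontinuity gives \eqref{eq:comp}.
\end{proof}

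\medskip
\noindent\textbf{Proof of Theorem \ref{thm:mink}.}
Product tori give equality by direct computation. We assume that $b\le\pi^2$, and show that $b=\pi^2$ and that $\Sigma$ bounds a tube. If $|D|=\pi^2/2$, this follows from \eqref{eq:cheeger} and its equality case. So let $|D|>\pi^2/2$.

For small $s>0$, the set $\{d\ge s\}$ has a component of volume greater than $\pi^2/2$, which is necessarily unique. Let $t$ be the supremum of such $s$, and let $Z$ be the intersection of these nested components. Then $Z$ is a component of $\{d\ge t\}$, and $|Z|\ge\pi^2/2$. The positive level sets of $d$ have zero volume, so $t<\pi/2$. We claim that
\begin{equation}\label{eq:claim}
2|Z|\le P(Z).
\end{equation}

Let $G$ consist of the points $x\in\Sigma$ such that $F_t(x)\in Z$ and $d(F_s(x))=s$ for some $s>t$. The map $F_t$ is injective on $G$. Near each point of $F_t(G)$, the function $d$ is smooth with unit gradient. Hence $P(Z)\ge\int_GJ_t$.

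For $s>t$, let $U_i$ be the components of the open set $Z\cap\{d>s\}$. By the choice of $t$, each has volume at most $\pi^2/2$. Every point of $\partial U_i$ is $F_s(x)$ for a nearest point $x\in G$.

The same $x$ cannot serve two different reduced boundaries. Indeed, both components would have density $\frac12$ at $F_s(x)$ and would avoid the ball of radius $s$ about $x$, so they would intersect. Thus \eqref{eq:cheeger} and the area formula give
\[
2|Z\cap\{d>s\}|\le\sum_iP(U_i)\le\int_G|J_s| .
\]
Letting $s\downarrow t$ proves \eqref{eq:claim}.

Combining \eqref{eq:claim} with Lemma \ref{lem:comp}, we find
\[
\pi^2\le2|Z|\le P(Z)\le b\le\pi^2 .
\]
So $b=\pi^2$, which proves \eqref{eq:mink}. Moreover $Z$ agrees, up to a null set, with a closed tube $T$ of radius $\pi/4$. Since $Z$ is closed, it contains $T$.

Now apply Lemma \ref{lem:comp} with $T$ in place of $Z$. Equality holds throughout \eqref{eq:comp}, so
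\[
a_0=A=\pi^2\cos2t,\qquad M=\pi^2\sin2t,\qquad t<\pi/4 .
\]
Use the first assertion of Lemma \ref{lem:ode}, with endpoints tending to $0$ and $t$. It gives
\[
a(s)\ge\pi^2\cos2(t-s)\qquad(0<s<t).
\]
The right side is the perimeter of the tube $K_s$, whose radius is $\pi/4+t-s$. Hence $\overline{K_s}$ is itself a minimizer. Its mean curvature for the inner normal is positive, so Lemma \ref{lem:min}(ii) shows that $\partial K_s\subset\{d=s\}$. As $s\downarrow0$, we see that $\Sigma$ contains the boundary of a tube. Since $\Sigma$ is connected, it equals that boundary.
\hfill$\Box$

\medskip
\noindent\textbf{Proof of Corollary \ref{cor}.}
We return to $S^3$. The triangle inequality for the vector $(1,|H|)$ and Cauchy--Schwarz give
\[
|\Sigma|^2+\Big(\int_\Sigma|H|\Big)^2\le\Big(\int_\Sigma\sqrt{1+H^2}\Big)^2\le|\Sigma|\,\W(\Sigma).
\]
Both are equalities when $H$ is constant. Together with \eqref{eq:mink}, this proves the first two assertions. The second implies $|\Sigma|+\W(\Sigma)\ge4\pi^2$, which is the third. Finally, on $T_r$,
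\[
\frac{\W-2\pi^2}{\int H^2}=\frac1{1+\sin2r},
\]
and this tends to $\frac12$ as $r\to\pi/4$.
\hfill$\Box$

\section{Surfaces of higher genus}\label{sec:genus}

\noindent\textbf{Proof of Theorem \ref{thm:genus}.}
By Theorem \ref{thm:mink}, inequality \eqref{eq:mink} is strict in genus $g\ge3$.

Choose a point of the Clifford torus and a small $\rho>0$. Near this point, write the torus as a graph over its tangent great sphere. Cut off the height function within distance $2\rho$, so that the surface becomes totally geodesic within distance $\rho$. The curvature remains bounded.

In normal coordinates, replace the resulting flat disc by the $\rho$-dilate of a fixed embedded surface which has $(g-1)/2$ handles and is flat near its boundary. The inserted piece has area $O(\rho^2)$ and curvature $O(\rho^{-1})$. Make the antipodal modification at the opposite point.

We obtain an embedded antipodally symmetric surface of genus $g$, with area $2\pi^2+O(\rho^2)$ and $\int|H|=O(\rho)$. Letting $\rho\to0$ completes the proof.
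\hfill$\Box$

\begin{thebibliography}{99}
\bibitem{BP} C. Bavard and P. Pansu, \emph{Sur le volume minimal de $\mathbb R^2$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986), 479--490.
\bibitem{BZ} Y. Bi and J. Zhou, \emph{Quantitative stability of the Clifford torus as a Willmore minimizer}, preprint, 2025.
\bibitem{Bray} H. Bray, \emph{The Penrose inequality in general relativity and volume comparison theorems involving scalar curvature}, Ph.D. thesis, Stanford University, 1997.
\bibitem{DHMT} J. Dalphin, A. Henrot, S. Masnou and T. Takahashi, \emph{On the minimization of total mean curvature}, J. Geom. Anal. \textbf{26} (2016), 2729--2750.
\bibitem{Gr} M. Gromov, \emph{Metric inequalities with scalar curvature}, Geom. Funct. Anal. \textbf{28} (2018), 645--726.
\bibitem{HH} L. Heller and S. Heller, \emph{Free and constrained Willmore minimizers of high genus in the 3-sphere}, arXiv:2612.20883.
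\bibitem{HI} G. Huisken and T. Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. \textbf{59} (2001), 353--437.
\bibitem{LY} P. Li and S.-T. Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. \textbf{69} (1982), 269--291.
\bibitem{Mag} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.
\bibitem{MM} M. Marcus and V. J. Mizel, \emph{Transformations by functions in Sobolev spaces and lower semicontinuity for parametric variational problems}, Bull. Amer. Math. Soc. \textbf{79} (1973), 790--795.
\bibitem{MN} F. C. Marques and A. Neves, \emph{Min-max theory and the Willmore conjecture}, Ann. of Math. \textbf{179} (2014), 683--782.
\bibitem{MoN} A. Mondino and H. T. Nguyen, \emph{A gap theorem for Willmore tori and an application to the Willmore flow}, arXiv:1308.4238.
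\bibitem{MR} S. Montiel and A. Ros, \emph{Minimal immersions of surfaces by the first eigenfunctions and conformal area}, Invent. Math. \textbf{83} (1986), 153--166.
\bibitem{NW} R. Ni and P. Wang, \emph{The Willmore conjecture for 2-tori in the $n$-sphere}, arXiv:2612.14351.
\bibitem{RR} M. Ritor\'e and A. Ros, \emph{Stable constant mean curvature tori and the isoperimetric problem in three space forms}, Comment. Math. Helv. \textbf{67} (1992), 293--305.
\bibitem{Ros} A. Ros, \emph{The Willmore conjecture in the real projective space}, Math. Res. Lett. \textbf{6} (1999), 487--493.
\bibitem{Tam} I. Tamanini, \emph{Boundaries of Caccioppoli sets with H\"older-continuous normal vector}, J. Reine Angew. Math. \textbf{334} (1982), 27--39.
\bibitem{Top} P. Topping, \emph{Towards the Willmore conjecture}, Calc. Var. Partial Differential Equations \textbf{11} (2000), 361--393.
\bibitem{Will} T. J. Willmore, \emph{Note on embedded surfaces}, An. \c{S}ti. Univ. ``Al. I. Cuza'' Ia\c{s}i Sec\c{t}. I a Mat. \textbf{11B} (1965), 493--496.
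\end{thebibliography}

\end{document}
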